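\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\PP}{\mathbb P}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\E}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill\rule{6pt}{6pt}\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{co}[thm]{Corollary}
\newtheorem{dt}[thm]{Definition}
\newtheorem{re}[thm]{Remark}

\begin{document}
\title{Smooth Fillings of Lens Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We exhibit lens spaces $L(p,q)$, with $p$ arbitrarily large, such that every smooth oriented 4-manifold bounding $L(p,q)$ has mod 2 second Betti number at least a constant times $\log p$. This order of growth is optimal. In particular, no closed simply connected 4-manifold contains smooth copies of all lens spaces.
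The proof rests on an existence theorem for instantons: every metric on a closed simply connected 4-manifold $X$ admits an anti-self-dual $SO(3)$-connection with $w_2=w_2(X)$ and $-p_1\le 3b^++b^-$. The bound is sharp, and for other fundamental groups it holds with a correction for the 2-torsion in $H_1(X)$.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Edmonds [E] proved that every lens space bounds a simply connected topological 4-manifold with $b_2\le2$, and embeds locally flatly in $\#_4(S^2\times S^2)$. It has been an open problem whether any such uniform bound holds in the smooth category. In this paper we show that there is none.

Unboundedness was known under restrictions on the intersection form: for spin manifolds by Aceto, Golla and Larson [AGL], and for definite manifolds by Aceto, McCoy and Park [AMP]. Fillings with $b_2=1$ are studied in [B] and [JPP]. Without a restriction on the form, the best result we know is due to Golla and Kegel [GK], who found lens spaces whose fillings with $H_1=0$ all have $b_2\ge3$. For other 3-manifolds, Daemi, Liu and Miller Eismeier [DLM] recently obtained arbitrarily large lower bounds, by showing that Fr\o yshov's invariant $q_3$ lies between $-b^+$ and $b^-$ of a filling. No invariant with this property can help here, since a lens space bounds definite plumbings of both signs.

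For a closed oriented 3-manifold $Y$ put
$$b(Y):=\min_V\ \dim H_2(V;\F)\ ,$$
where $V$ runs over all compact oriented smooth 4-manifolds with boundary $Y$. For simply connected $V$ this dimension is $b_2(V)$. Let $a\ge9$ be odd, let $n$ be even, and let $p/q=[a,\dots,a]$ be the Hirzebruch--Jung continued fraction of length $n$. Our main result (Theorem 7.2) is the estimate
$$\frac{a-8}{6a}\,n-\frac13\ \le\ b(L(p,q))\ \le\ n\ .$$
We also show that $b$ is unbounded on Seifert fibered homology spheres.

The main tool is an existence theorem which holds on every closed oriented Riemannian 4-manifold $X$ (Theorem 4.1). Let $t(X)$ be the dimension of ${\rm Tors}\,H_1(X;\Z)\otimes\F$. Then $X$ carries an anti-self-dual (ASD) connection in an $SO(3)$-bundle with
$$w_2=w_2(X)\ ,\qquad -p_1\le 3b^+(X)+b^-(X)+4t(X)\ .$$
For $w_2=0$, Taubes [T1] gave an existence threshold depending only on $b^+$. For general $w_2$ his method [T2] gives a threshold which depends on the metric. For our purpose the independence of the metric and the exact constants are both essential.

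The condition $w_2=w_2(X)$ says that the bundle comes from a $Spin^h$-structure. The Dirac operator of such a structure [OT] is real. On connected sums of projective planes we count, modulo 2, framed instantons for which an inhomogeneous Dirac equation can be solved. The count does not depend on the metric and turns out to be a determinant. Surgery and Wall's stabilization theorem then give the general case.

Stiefel--Whitney classes of real index bundles were introduced into gauge theory by Donaldson [D1]. The first of them underlies the torsion invariants of Fintushel and Stern [FS2]; Sasahira [S] extended these to non-spin manifolds and showed that they are non-trivial on $2\CP\#\CPb$. Cutting down moduli spaces by harmonic spinors goes back to Pidstrigach and Tyurin [PT]. Our count represents the Stiefel--Whitney class of degree $b^+$ on the framed moduli space, and it survives connected sums with any number of summands.

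To apply the existence theorem we choose a metric which forces an instanton to spend a prescribed amount of energy near given spheres. Energy arguments on orbifolds were used for definite manifolds by Fintushel and Stern [FS1] and by Furuta [F]. A sphere of odd square $m\ge3$ adds $3$ to $3b^++b^-$, but absorbs energy at least $4-\frac1m$. A chain of spheres of squares $(m,-1,m)$ adds $7$, but absorbs at least $9-\frac8{m+2}$. The excess has to be paid for by homology elsewhere in the manifold.

All manifolds are smooth and oriented. The {\it energy} $\E(A)$ of an $SO(3)$-connection is $\int|F_A|^2$, normalized so that $\E(A)=-p_1$ for ASD connections on closed manifolds and orbifolds. Thus a bubble carries energy at least $4$.

\section{Real spinors}

Let $X$ be a closed simply connected Riemannian 4-manifold. Fix a $Spin^c$-structure with spinor bundles $S^\pm$, and a connection in $\det S^+$. We identify the spinor bundles of different metrics in the usual way. An $SO(3)$-bundle with $w_2=w_2(X)$ has the form $su(E)$, where $E$ is a Hermitian 2-bundle with $\det E=\det S^+$. We regard its connections as connections in $E$ with the fixed determinant, and we use the gauge group $SU(E)$. By $F_A$ we always mean the trace-free curvature.

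The pair $(S^\pm,E)$ defines a $Spin^h$-structure, and the bundles $S^\pm\otimes E^\vee$ have structure group $SO(4)$ [OT, \S1]. Hence they are the complexifications of real bundles $H^\pm$ of rank 4, and a connection $A$ gives a real Dirac operator
$$D_A:\Gamma(H^+)\longrightarrow\Gamma(H^-)\ ,\qquad \ind_\R D_A=\tfrac14\bigl(p_1(su(E))-\sigma(X)\bigr)\ .$$
If $A$ is ASD, the Weitzenb\"ock formula [OT, Proposition 2.3] reduces to
\begin{equation}\label{W}
D_A^*D_A=\nabla_A^*\nabla_A+\tfrac14\,{\rm scal}\ .
\end{equation}

A {\it frame} at $x\in X$ is an isometry $\C^2\to E_x$ with a fixed determinant. The gauge group acts freely on framed connections.

Let $\Sigma\subset X$ be a closed connected oriented surface with a base point. Framed connections on $\Sigma$, modulo gauge, form a Hilbert manifold $\tilde{\mathcal B}_\Sigma$. The determinant lines of the operators $\bar\partial_A$, twisted by a fixed line bundle, form a complex line bundle $\mathcal L_\Sigma$ over $\tilde{\mathcal B}_\Sigma$. Up to sign, its Chern class is $\mu(\Sigma):=c_2(\mathbb E)/[\Sigma]$, where $\mathbb E$ is the universal bundle [DK, \S5.2].

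\begin{re}\label{jump}
Let $\Sigma$ be a sphere of square zero with a fixed metric. There are a constant $\kappa>0$ and a section of $\mathcal L_\Sigma$ which has no zeros on the set $\{\|F_A\|^2_{L^2(\Sigma)}\le\kappa\}$.
\end{re}

Indeed, $E|_\Sigma$ has even degree, and we twist it to have degree $-2$. The canonical section of the determinant line is non-zero unless $E|_\Sigma$ is unstable. By the Chern--Weil formula, a destabilizing subbundle forces a definite amount of curvature.

\section{Moduli spaces of framed instantons}

In this section and the next,
$$X=X_{u,v}:=u\,\CP\,\#\,v\,\CPb\ ,\qquad u\ge2\ .$$
For $l\ge0$ let $M_l$ be the moduli space of ASD connections with $w_2=w_2(X)$ and energy $3u+v-4l$. There are no flat connections, since $w_2(X)\neq0$. We call a metric {\it good} if all points of all $M_l$ are irreducible and regular. Since $b^+\ge2$, good metrics are dense, and any two of them are joined by a path along which there are no reducibles and the parametrized moduli spaces are regular [DK, \S4.3].

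Let $\tilde M_l\to M_l$ be the $SO(3)$-bundle of connections framed at a point $x_0$. We have
\begin{equation}\label{dim}
\dim\tilde M_l=3u+2v-8l\ ,\qquad \ind D_A=l-u\quad\hbox{for }[A]\in M_l\ .
\end{equation}

We fix the following data, independently of the metric:
\begin{itemize}
\item Connected oriented surfaces $\Sigma_1,\dots,\Sigma_{u+v}$ in general position, whose classes form a basis of $H_2(X;\F)$.
\item An embedded arc $\gamma$ starting at $x_0$, which meets each $\Sigma_i$ in exactly one point $y_i$, the $y_i$ being distinct.
\item Closed balls $B_1,\dots,B_J$, $J>3u+v$, each meeting $\gamma$ in a diameter.
\item Smooth functions $\rho_j:X\to[0,1]$ with $\rho_j=1$ near $B_j$, whose supports are disjoint from each other and from the surfaces.
\end{itemize}
We trivialize $S^\pm$ near $\gamma\cup\bigcup B_j$, and take the connection in $\det S^+$ to be trivial there.

Let $A$ be a connection and $\varphi$ a frame at $x_0$. Parallel transport along $\gamma$ gives frames at the $y_i$ and at the centres of the $B_j$. Radial transport then trivializes $E|_{B_j}$, and hence identifies $H^\pm|_{B_j}$ with $B_j\times\R^4$. Choose a smooth function $\theta:\R\to[0,1]$ with $\theta=1$ on $(-\infty,1]$ and $\theta=0$ on $[2,\infty)$, and put
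$$c_j(A):=\theta\Bigl(\int_X\rho_j\,e_A\Bigr)\ ,$$
where $e_A$ is the energy density. Since $J>3u+v$, every $[A]\in M_0$ has $c_j(A)=1$ for some $j$.

A {\it perturbation} $\pi=(K_j,s_i)$ consists of smooth maps
$$K_j:X\longrightarrow{\rm Hom}(\R^4\oplus\R,\R^4)$$
supported in $B_j$, and of sections $s_i$ of $\mathcal L_{\Sigma_i}$. We take $\pi$ in a separable Banach affine space, which contains a dense set of maps $K_j$ and enough sections to vary $s_i$ arbitrarily at any one of its zeros. If $\Sigma_i$ is a sphere of square zero, we require $s_i$ to agree with the section of Remark \ref{jump} on the set $\{\|F_A\|^2\le\kappa\}$. The two requirements are compatible, because $s_i$ has no zeros on this closed set.

\begin{dt}
$Z(g,\pi)$ is the space of gauge equivalence classes of triples $(A,\varphi,[\Psi:\lambda])$, with $[A,\varphi]\in\tilde M_0$ and $[\Psi:\lambda]$ a real line in $\Gamma(H^+)\oplus\R$, which satisfy
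\begin{equation}\label{Z}
\left\{\begin{array}{rcl}
D_A\Psi+\sum_jc_j(A)\,K_j(\Psi,\lambda)&=&0\\[3pt]
s_i(A,\varphi)&=&0\ ,\qquad i=1,\dots,u+v\ .
\end{array}\right.
\end{equation}
\end{dt}

By (\ref{dim}), its expected dimension is $(3u+2v)-u-2(u+v)=0$.

\begin{pr}\label{inv}
For a good metric $g$ and generic $\pi$, the set $Z(g,\pi)$ is finite. Its parity does not depend on $(g,\pi)$.
\end{pr}

\pf \underline{Transversality}. Consider a solution of (\ref{Z}) and an index $j$ with $c_j(A)\ne0$. The pair $(\Psi(x),\lambda)$ is non-zero on a non-empty open subset of $B_j$. This is clear if $\lambda\ne0$, and follows from unique continuation if $\lambda=0$. Let $\Phi$ lie in the cokernel of the linear operator in (\ref{Z}), and suppose that it is orthogonal to all variations $\delta K_j(\Psi,\lambda)$. Then $\Phi$ vanishes on this open subset, hence everywhere, again by unique continuation. The sections $s_i$ can be varied independently. Thus the equations are transverse when $\pi$ is allowed to vary. By the Sard--Smale theorem, $Z(g,\pi)$ is a 0-manifold for generic $\pi$, and a generic path of pairs $(g,\pi)$ gives a 1-dimensional cobordism. It remains to prove that these spaces are compact.

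\underline{Limits}. Take a sequence of solutions $(A_\nu,\varphi_\nu,[\Psi_\nu:\lambda_\nu])$ for convergent $(g_\nu,\pi_\nu)$, normalized by $\|\Psi_\nu\|_{L^2}^2+\lambda_\nu^2=1$. We pass to subsequences freely. By Uhlenbeck's theorem, $A_\nu$ converges modulo gauge to some $[A]\in M_l$ outside a set $T$ of at most $l$ bubble points. The parallel frames converge on each component of $\gamma\setminus T$. The numbers $c_j(A_\nu)$ converge to limits $c_j$, one of which is $1$. We have $c_j=c_j(A)$ if $T$ misses ${\rm supp}\,\rho_j$. If $T$ meets $B_j$, then $c_j(A_\nu)=0$ for large $\nu$.

By (\ref{W}) and (\ref{Z}), $\|\nabla_{A_\nu}\Psi_\nu\|_{L^2}$ is bounded. By the Kato and Sobolev inequalities, so is $\|\Psi_\nu\|_{L^4}$. Hence no $L^2$-norm is lost at $T$, and $(\Psi_\nu,\lambda_\nu)$ converges outside $T$ to a pair $(\Psi,\lambda)\neq0$. Since $\Psi\in L^4$ and $\nabla_A\Psi\in L^2$, the spinor $\Psi$ is of class $L^2_1$ on $X$. It solves the first equation in (\ref{Z}), formed with the limiting frames and the coefficients $c_j$. The equation $s_i=0$ persists whenever $\Sigma_i\cap T=\emptyset$. If $l=0$, we have found a convergent subsequence.

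\underline{Exclusion of bubbles}. Suppose $l>0$. Mark the centres of those balls, and the points $y_i$ of those surfaces, which miss $T$. The {\it type} of the limit records $l$, which surfaces, balls and supports meet $T$, and how the marked points are grouped by the components of $\gamma\setminus T$. There are finitely many types.

For each type, let $N$ be the manifold of gauge equivalence classes of the following objects: a connection in $M_l$; one parallel frame for each group of marked points; and a real number $c_j$ for each $j$ such that $T$ meets ${\rm supp}\,\rho_j$ but not $B_j$. The remaining $c_j$ are $c_j(A)$ or $0$ as above, and we require that not all $c_j$ vanish. Then
$$\dim N\le\dim\tilde M_l+3\,|T\cap\gamma|+\sum_j|T\cap{\rm supp}\,\rho_j|\ .$$
The transversality argument applies without change to the limiting equations over $N$. Their expected dimension is
$$\dim N+(l-u)-2\,\#\{i\mid\Sigma_i\cap T=\emptyset\}\ \le\ -7l+\sum_{x\in T}w(x)\ .$$
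Here the weight $w(x)$ receives $3$ if $x\in\gamma$, $1$ if $x$ lies in a support, and $2$ for every surface through $x$. A point of $\gamma$ lies on at most one surface, no point lies on three surfaces, and the supports miss the surfaces. Therefore $w(x)\le5$, and the expected dimension is at most $-2l\le-2$. Such limits do not occur for generic $\pi$, nor along a generic path.
\qed

The proof shows that the parity can be computed from any pair $(g,\pi)$, with $g$ good, for which the equations (\ref{Z}) and the limiting equations of all types are transverse.

\section{Connected sums of projective planes}

We recall the instantons of least energy with $w_2\neq0$ for the Fubini--Study metric.

On $\CP$ the energy is congruent to $3$ mod $4$. There is exactly one ASD connection of energy 3. It corresponds to the holomorphic tangent bundle, and is irreducible and regular [DK, \S4.1]. The framed moduli space is $SU(2)/\pm1=SO(3)$.

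On $\CPb$ the energy is congruent to $1$ mod $4$. All ASD connections are unobstructed, because the metric is anti-self-dual with positive scalar curvature [AHS]. In energy 1 the expected dimension is $-1$, so there is only the reducible connection. The framed moduli space is $SU(2)/U(1)=S^2$.

By (\ref{W}), $D_A$ is injective in both cases. Its cokernel has dimension 1 on $\CP$, and is zero on $\CPb$.

\begin{pr}\label{odd}
The parity in Proposition \ref{inv} is odd.
\end{pr}

\pf Attach the $u+v$ summands, with their Fubini--Study metrics, by thin necks to a round $S^4$ which contains $x_0$. When the necks shrink, any Uhlenbeck limit has energy at least 3 on each $\CP$ and at least 1 on each $\CPb$. So for sufficiently thin necks, $M_l$ is empty for $l>0$. In $M_0$ no energy is left for bubbles or for $S^4$. All the limiting connections are unobstructed. The gluing theorem for connected sums ([D1], [DK, \S\S7.2, 7.3]) therefore shows that the metric $g$ is good, and that
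$$\tilde M_0\cong SO(3)^u\times(S^2)^v\ .$$
Away from the neck, the family of framed bundles over each summand is pulled back from the corresponding factor. We write
$$H^*(\tilde M_0;\F)=\F[\xi_1,\dots,\xi_u,\eta_1,\dots,\eta_v]/(\xi_i^4,\eta_j^2)\ ,\quad\deg\xi_i=1,\ \deg\eta_j=2\ .$$

By linear gluing [DK, \S7.1], the operators $D_A$ are injective, and their cokernels form a bundle $W$ which is the sum of the cokernel bundles of the summands. The stabilizer $-1$ acts by $-1$ on the cokernel line of $\CP$. Hence
$$w_u(W)=\xi_1\cdots\xi_u\ .$$

Next we compute the classes $\mu(\Sigma)$. On a line in the $i$-th copy of $\CP$ the bundle $E$ has odd degree. So $\bar\partial_A$ has odd index, and $-1$ acts non-trivially on the determinant line. The resulting line bundle is the complexification of the non-trivial real line bundle on $SO(3)$, and $\mu\equiv\xi_i^2$ mod 2. On a line in the $j$-th copy of $\CPb$ we have $E=\OO(d)\oplus\OO(d+1)$. The stabilizer $U(1)$ acts on the determinant line with weight $\pm1$, and $\mu\equiv\eta_j$.

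Write $\mu_1,\dots,\mu_{u+v}$ for these classes; their squares vanish. Let $Q$ be the matrix which expresses the $[\Sigma_i]$ in the basis of lines. Since $\mu$ is linear,
$$w_u(W)\prod_i\mu(\Sigma_i)=\det Q\cdot w_u(W)\,\mu_1\cdots\mu_{u+v}=\det Q\cdot\prod_i\xi_i^3\prod_j\eta_j\ \ne\ 0\ .$$

Now take $K_j(\Psi,\lambda)=\lambda\zeta_j$ with generic $\zeta_j$, and take generic $s_i$. Since $D_A$ is injective, every solution of (\ref{Z}) has $\lambda\ne0$. Thus $Z(g,\pi)$ is the zero set of a section of $W\oplus\bigoplus\mathcal L_{\Sigma_i}$ over the closed manifold $\tilde M_0$. As $\lambda\neq0$, variations of the $\zeta_j$ and $s_i$ suffice to make this section transverse. Its number of zeros is odd by the last formula.
\qed

\begin{co}\label{spheres}
Let $u\ge2$, and let $S_1,\dots,S_r\subset X_{u,v}$ be disjoint spheres of square zero which are linearly independent in $H_2(X_{u,v};\F)$. Fix metrics on the $S_i$. There is a constant $\kappa>0$ such that every good metric on $X_{u,v}$ admits an ASD connection $A$ with
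$$w_2=w_2(X_{u,v})\ ,\qquad\E(A)=3u+v\ ,\qquad\|F_A|_{S_i}\|^2_{L^2(S_i)}>\kappa\quad\hbox{for all }i\ .$$
\end{co}

\pf Include the $S_i$ among the surfaces $\Sigma_i$, and take a point of $Z(g,\pi)$.
\qed

\section{The existence theorem}

We put $\beta(X):=3b^+(X)+b^-(X)$.

We need the fact that an ASD connection of finite energy on the complement of an embedded circle extends smoothly across the circle, on a suitable extension of the bundle. This is a special case of the theorem of Sibner and Sibner [SS]. They show that a connection with $L^2$ curvature on the complement of a surface has a limit holonomy around the surface, and extends as an $L^2_1$ connection when this holonomy is trivial. Locally the circle lies in a disc, and the limit holonomy around this disc is trivial. The extension is ASD, hence smooth in a Coulomb gauge.

\begin{thm}\label{exist}
Let $(X,g)$ be a closed connected oriented Riemannian 4-manifold. There is a $g$-ASD connection $A$ in an $SO(3)$-bundle with $w_2=w_2(X)$ such that
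$$\E(A)\le\beta(X)+4t(X)\ .$$
\end{thm}

\pf Choose disjoint circles $\gamma_1,\dots,\gamma_r$ which normally generate $\pi_1(X)$. Surgery on them gives a simply connected manifold $X'$. Comparing Euler characteristics and signatures, we find $b^\pm(X')=b^\pm(X)+r-b_1(X)$.

Let $S_i\subset X'$ be the sphere of square zero which replaces $\gamma_i$. The homology sequence of the pair $(X',X'\setminus\bigcup S_i)$ contains
$$H_2(X';\F)\longrightarrow\F^{\,r}\longrightarrow H_1(X;\F)\longrightarrow0\ ,$$
where the first map is intersection with the $S_i$. Hence the $S_i$ span a subspace of $H_2(X';\F)$ of dimension $r':=r-b_1(X)-t(X)$. We may assume that $S_1,\dots,S_{r'}$ are independent.

The form of $X'\#\CP\#\CPb$ is odd and indefinite, hence diagonal. By the theorems of Wall [W1], [W2], for large $k$ the manifold $X'':=X'\#k(\CP\#\CPb)$ is diffeomorphic to some $X_{u,v}$ with $u\ge2$. Note that
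\begin{equation}\label{budget}
3u+v=\beta(X)+4t(X)+4r'+4k\ .
\end{equation}

Let $X^\circ$ be the complement in $X$ of the circles and of the $2k$ points at which the summands are attached. Performing the surgeries and the connected sums in smaller and smaller neighbourhoods, we can choose good metrics $g_\nu$ on $X''$ which converge
\begin{itemize}
\item to $g$ on compact subsets of $X^\circ$,
\item to the Fubini--Study metric on compact subsets of each punctured summand,
\item to a product metric on a neighbourhood $S_i\times D^2$ of each $S_i$.
\end{itemize}
Let $A_\nu$ be the connection given by Corollary \ref{spheres} for $g_\nu$ and $S_1,\dots,S_{r'}$. By the small-energy estimate for ASD connections, there is an $\varepsilon>0$ such that $A_\nu$ has energy at least $\varepsilon$ on $S_i\times D^2$ for all $i\le r'$ and all large $\nu$.

A subsequence converges, away from finitely many points, on $X^\circ$ and on the punctured summands. After removing singularities we get ASD connections on the summands, with $w_2\neq0$, and an ASD connection $A$ on $X$. The former have total energy at least $4k$. The latter has $w_2=w_2(X)$, because removing circles and points induces an injection on $H^2(\,\cdot\,;\F)$.

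We claim that energy at least 4 is lost along each $\gamma_i$ with $i\le r'$. Let $N_i\cong S^1\times D^3$ be a thin tube around $\gamma_i$, such that $\E(A|_{N_i})<\varepsilon$ and $\partial N_i$ contains no bubble point. Let $N_i'\cong D^2\times S^2$ be the region of $X''$ which replaces $N_i$. Near $\partial N_i$ the connections $A_\nu$ converge to $A$. So we can patch $A_\nu|_{N_i'}$ and $A|_{N_i}$ to a connection over $N_i'\cup\overline{N_i}\cong S^4$. Every $SO(3)$-bundle over $S^4$ has $p_1\in4\Z$, and the Chern--Weil formula gives
$$\E(A_\nu|_{N_i'})-\E(A|_{N_i})+o(1)\in4\Z\ .$$
This number is positive for large $\nu$, so $\E(A_\nu|_{N_i'})\ge4-o(1)$, as claimed.

By (\ref{budget}), the energy of $A$ outside the tubes is at most $\beta(X)+4t(X)$. The tubes can be taken arbitrarily thin.
\qed

\begin{re}
The bound is sharp for all values of $b^+$ and $b^-$. As in the proof of Proposition \ref{odd}, a metric on $X_{u,v}$ with thin necks has no such connection of energy less than $3u+v$.
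\end{re}

\section{Instantons on weighted projective planes}

Let $m\ge3$ be odd, and let $\PP_m:=\PP(1,1,m)$, with coordinates $(x,y,z)$. It has one cone point $(0,0,1)$, whose local group $\Z/m$ acts by scalars. The curve $C=\{z=0\}$ has square $m$. The complement of a neighbourhood of the cone point is the disc bundle $D(m)$ over $S^2$ with Euler number $m$. A meridian of $C$ represents the generator $\zeta^{\pm1}$ of the local group, where $\zeta=e^{2\pi i/m}$.

The orbifold line bundle $\OO(d)$ has square $d^2/m$ and degree $d$ on $C$, and the canonical bundle is $\OO(-m-2)$. For a smooth orbifold bundle $F$, we write $\chi(F)$ for the index of the twisted Dolbeault operator $\bar\partial+\bar\partial^*$. This is the Dirac operator of the canonical $Spin^c$-structure. Counting monomials gives
$$\chi(\OO(d))=d+1\quad(0\le d<m)\ ,\qquad\chi(\OO(d))=0\quad(-m-2<d<0)\ .$$

\begin{lm}\label{bundles}
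An orbifold $SO(3)$-bundle over $\PP_m$ with $w_2\cdot C\ne0$ has the form $su(F)$ with $\det F=\OO(-1)$. There are integers $a$ and $l$, $0\le a\le\frac{m-1}2$, such that $\zeta$ acts on the fibre of $su(F)$ at the cone point by a rotation through $\pm2\pi(2a+1)/m$, and
$$-p_1=4l-\frac{(2a+1)^2}m\ ,\qquad\chi(F(d))=\chi(\OO(d+a))+\chi(\OO(d-a-1))-l\ .$$
\end{lm}

\pf The lift exists because $c_1(\OO(-1))$ reduces to $w_2$ on $D(m)$. The isotropy weights of $F$ add up to $-1$ mod $m$, so they are $a$ and $-a-1$ for some $a$ in the given range. Then $F$ is isomorphic to $\OO(a)\oplus\OO(-a-1)$ outside a ball around a smooth point. The second Chern classes of the two bundles differ by an integer $l$, and the formulas follow by excision.
\qed

We give $\PP_m$ an orbifold K\"ahler metric which is flat near the cone point. The complement of this point is conformal to $D(m)$ with a round cylindrical end. A {\it broken instanton} on $D(m)$ consists of an ASD connection $A_0$ on this manifold, with $w_2\cdot C\ne0$, followed by finitely many ASD connections $A_1,A_2,\dots$ on $\R\times\partial D(m)$. All of them have finite energy, and consecutive flat limits agree. Its energy is the sum of the $\E(A_i)$. We call it {\it special} if its last flat limit sends the meridian to a rotation through $\pm2\pi/m$.

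\begin{pr}\label{disc}
A broken instanton on $D(m)$ has energy at least $4-\frac1m$. If it is not special, it has energy at least $8-\frac9m$.
\end{pr}

\pf By Uhlenbeck's removable singularity theorem, $A_0$ extends to $\PP_m$, and the other $A_i$ extend to the round orbifold $S^4/(\Z/m)$. Lift their bundles to $U(2)$-bundles $F_i$ which match at the cone points, with $\det F_0=\OO(-1)$ and with $\det F_i$ flat for $i>0$. The connected sum along the cone points is a bundle $F$ over $\PP_m$. Its isotropy is the last flat limit, and $-p_1(su(F))$ is the total energy. By excision,
$$\chi(F)=\chi(F_0)+\sum_{i>0}\ind D_i\ ,$$
where $D_i$ is a $Spin^c$ Dirac operator with flat determinant, twisted by $F_i$.

The scalar curvature of $S^4/(\Z/m)$ is positive and $A_i$ is ASD. So $D_i$ is injective by the Weitzenb\"ock formula, and $\ind D_i\le0$. The connection $A_0$, together with a Hermitian--Einstein connection in $\OO(-1)$, makes $F_0$ a holomorphic Hermitian--Einstein bundle. Both $F_0$ and $F_0^\vee(-m-2)=F_0(-m-1)$ have negative degree, so neither has a non-zero holomorphic section. By Serre duality, $\chi(F_0)\le0$.

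Thus $a+1-l=\chi(F)\le0$ in the notation of Lemma \ref{bundles}, and the energy is at least
$$4(a+1)-\frac{(2a+1)^2}m\ .$$
This expression increases with $a$ for $0\le a\le\frac{m-1}2$. Its values at $a=0$ and $a=1$ are the two stated bounds, and for $a=0$ the instanton is special.
\qed

Now let $B(m)$ be the linear plumbing of three spheres with squares $(m,-1,m)$. Remove thin disc bundle neighbourhoods of the two outer spheres, and cone off the three boundary components. We obtain a closed orbifold $R_m$. Since $B(m)$ has $b^+=2$ and $b^-=1$, the orbifold $R_m$ is negative definite.

\begin{lm}\label{cover}
Put $k:=m+2$, and let the generator $g$ of $G=\Z/m$ act on $\PP_k$ by $g(x,y,z)=(\zeta x,y,\zeta z)$. Then $R_m\cong\overline{\PP}_k/G$. The two removed spheres correspond to the two fixed points of $G$ on $C$, and their meridians represent $g^{\pm1}$.
\end{lm}

\pf We use the description of torus actions by isotropy vectors [OR]. The plumbing $B(m)$ has a $T^2$-action whose invariant surfaces are a fibre disc, the three spheres, and another fibre disc. Their isotropy vectors satisfy $v_{i-1}+v_{i+1}=-e_iv_i$, where $e_i$ is the square of the $i$-th sphere. We can take
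$$v_0=(-m-1,-1),\quad v_1=(1,0),\quad v_2=(1,1),\quad v_3=(0,1),\quad v_4=(-1,-m-1).$$
So $R_m$ is the $T^2$-orbifold over a triangle with vectors $v_0,v_2,v_4$. These satisfy $v_0+v_4+kv_2=0$, which is the relation defining $\PP_k$, with $v_0,v_4,v_2$ corresponding to $x,y,z$. They span a sublattice of index $m$ in $\Z^2$. The quotient group is generated by $v_1=-(v_0+v_2)/m$, which acts as $g^{-1}$. Finally, the two meridians are the circles $v_1$ and $v_3=v_2-v_1$.
\qed

The group $G$ acts freely outside the three vertices of $\PP_k$. At the two vertices on $C$, the element $g$ acts on the tangent space by the scalars $\zeta$ and $\zeta^{-1}$.

The metric on $\PP_k$ induced by the round $S^5$ is $G$-invariant and has positive sectional curvature. By cutting off in normal coordinates on small balls we make it flat near the three vertices. The change is small in $C^1$ and bounded in $C^2$, so the conformal Laplacian stays positive. We use the resulting conformal class on $R_m$.

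\begin{pr}\label{middle}
Let $A$ be an ASD connection of finite energy on the smooth part of $R_m$, in a bundle whose $w_2$ is that of the tangent bundle. Suppose that its limits send both meridians to rotations through $\pm2\pi/m$. Then
$$\E(A)\ge\frac{(m-2)^2}{m(m+2)}\ .$$
\end{pr}

\pf The connection lifts to a $G$-invariant orbifold connection on $\PP_k$, which is self-dual for the complex orientation. Its bundle has $w_2\cdot C\equiv k\equiv1$. We apply Lemma \ref{bundles} on $\PP_k$, and put $j:=-l$ and $c:=2a+1$. Then
\begin{equation}\label{en}
m\,\E(A)=p_1=4j+\frac{c^2}k\ .
\end{equation}
Choose a lift of the $G$-action to $\OO(-1)$. Since $m$ is odd, the action then lifts to $F$.

Every line bundle on $\PP_k$ has a connection with self-dual curvature, because $b^-=0$. The conformal class contains a $G$-invariant metric of positive scalar curvature. Hence, by the Weitzenb\"ock formula on negative spinors, the Dirac operator twisted by any $F(d)$ is surjective. Its equivariant index $\chi_G(F(d))$ is therefore an actual representation of $G$. Taking $d=-a-1$ and $d=0$ we find
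\begin{equation}\label{j}
j\ge0\ ,\qquad\dim\chi_G(F)=a+1+j\ .
\end{equation}

By the equivariant index theorem,
\begin{equation}\label{res}
\chi_G(F)=\chi_G(F\otimes\OO(-C))+\chi_G(F|_C)\ ,
\end{equation}
and the first term on the right is an actual representation as well. We compute the second. Call the fixed points on $C$ $0$ and $\infty$. There is a generator $\tau$ of the character group, with $\tau(g)=\zeta^{\pm1}$, such that a line bundle of degree $d$ with fibre $\tau^\alpha$ at $0$ has fibre $\tau^{\alpha+d}$ at $\infty$. Its index is $\tau^\alpha(1-\tau^{d+1})/(1-\tau)$.

By hypothesis, the two characters in the fibre of $F$ differ by $\tau^{\pm1}$ at both fixed points. After twisting by a character, the fibre at $0$ is $1+\tau$. Since $F|_C$ has degree $-1$, the fibre at $\infty$ has trivial determinant. So it is $\tau^h+\tau^{h+1}$, where $h:=\frac{m-1}2$. The sum of the line bundles with $(\alpha,d)=(0,h)$ and $(\alpha,d)=(1,-h-1)$ has the same degree and the same two fibres. By the fixed point formula it has the same index:
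$$\chi_G(F|_C)=\sum_{i=1}^{h}\tau^i-\sum_{i=1}^{h-1}\tau^{-i}\ .$$
All characters which occur here are distinct. By (\ref{res}), $\chi_G(F)$ contains $\tau,\dots,\tau^h$. Now (\ref{j}) gives $a+1+j\ge h$, that is, $2j\ge m-2-c$.

If $c\ge m-2$, then (\ref{en}) is at least $(m-2)^2/k$, because $j\ge0$. If $c<m-2$, then
$$4j\ge2(m-2-c)\ge\frac{(m-2)^2-c^2}k\ ,$$
and the same bound follows.
\qed

\section{Configurations of spheres}

\begin{thm}\label{conf}
Let $X$ be a closed connected oriented 4-manifold which contains pairwise disjoint copies of
$$D(m_1),\dots,D(m_r)\ ,\qquad B(n_1),\dots,B(n_s)\ ,$$
where all $m_i,n_j\ge3$ are odd. Then
$$\sum_{i=1}^r\Bigl(4-\frac1{m_i}\Bigr)+\sum_{j=1}^s\Bigl(9-\frac8{n_j+2}\Bigr)\ \le\ 3b^+(X)+b^-(X)+4t(X)\ .$$
\end{thm}

\pf Cut $X$ along the boundaries of all these pieces, and along the boundaries of the two disc bundles inside each $B(n_j)$. All these hypersurfaces are lens spaces. Give the pieces the conformal structures of Section 5, give the rest of $X$ any metric with round cylindrical ends, and join them by necks of length $\nu$. For each $\nu$, Theorem \ref{exist} provides an ASD connection with $w_2=w_2(X)$ and energy at most $\beta(X)+4t(X)$.

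Flat connections on lens spaces are non-degenerate, so the compactness theorem for long necks applies ([D2, Chapter 5], [MMR]). A subsequence converges, away from finitely many points, to ASD connections of finite energy on the pieces, joined by chains of ASD connections on the cylinders. Consecutive flat limits agree, $w_2$ is unchanged on each piece, and the total energy is at most $\beta(X)+4t(X)$.

We assign to each disc bundle the whole chain on the adjacent neck. This gives a broken instanton, whose last flat limit is the limit of the connection on the neighbouring piece. By Proposition \ref{disc}, $D(m_i)$ contributes at least $4-1/m_i$.

Consider a piece $B(n)$. If one of its two broken instantons is not special, they contribute together at least
$$\Bigl(4-\frac1n\Bigr)+\Bigl(8-\frac9n\Bigr)\ \ge\ 9-\frac8{n+2}\ .$$
If both are special, Proposition \ref{middle} applies to the connection on $R_n$. The contribution of $B(n)$ is then at least
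$$2\Bigl(4-\frac1n\Bigr)+\frac{(n-2)^2}{n(n+2)}\ =\ 9-\frac8{n+2}\ .$$
\qed

The link of the singularity $A_{m-1}$ is $\partial D(m)$ as an oriented manifold. Replacing the cone by $D(m)$ raises $b^+$ by one and does not change the fundamental group of the underlying space. So we obtain:

\begin{co}
Let $X$ be a closed connected oriented 4-orbifold whose singularities are isolated points of types $A_{m_i-1}$, with all $m_i$ odd. Then
$$\sum_i\Bigl(1-\frac1{m_i}\Bigr)\le3b^+(X)+b^-(X)+4t(X)\ .$$
\end{co}

\section{Fillings}

\begin{lm}\label{glue}
Let $Y$ be a rational homology sphere, and let $X=V\cup_YP$, where $V$ and $P$ are compact and connected, with boundary $Y$, and $P$ is simply connected. Then
$$\beta(X)+4t(X)\le\beta(P)+3\dim H_2(V;\F)\ .$$
\end{lm}

\pf We have $\beta(X)=\beta(P)+\beta(V)\le\beta(P)+3b_2(V)$. Moreover
$$H_1(X)\cong H_1(V,Y)\cong H^3(V)\ .$$
So the torsion of $H_1(X)$ is isomorphic to the torsion of $H_2(V)$. It is also a quotient of the torsion of $H_1(V)$, because $H_1(Y)$ is finite. The universal coefficient theorem gives $\dim H_2(V;\F)\ge b_2(V)+2t(X)$.
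\qed

We come to the main result. Note that $b(Y)$ does not depend on the orientation of $Y$.

\begin{thm}\label{main}
Let $a\ge9$ be odd, let $n\ge2$ be even, and let $p/q=[a,\dots,a]$ have length $n$. Every compact oriented smooth 4-manifold $V$ with boundary $L(p,q)$ satisfies
$$\dim H_2(V;\F)\ \ge\ \frac{a-8}{6a}\,n-\frac13\ .$$
In particular, the least second Betti number of a smooth simply connected filling is unbounded on lens spaces.
\end{thm}

\pf With a suitable orientation, $L(p,q)$ bounds the positive definite linear plumbing of $n$ spheres of square $a$. Blow up the $n-1$ intersection points, and one further point on each of the two end spheres. The result is a simply connected manifold $P$ with $b^+=n$ and $b^-=n+1$, so that $\beta(P)=4n+1$.

The proper transforms of the $n$ spheres are disjoint and have square $a-2$. Group them into $n/2$ consecutive pairs. Each pair, together with the exceptional sphere joining it, has a neighbourhood $B(a-2)$, and these neighbourhoods can be chosen disjoint.

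We may assume that $V$ is connected, and we orient it so that $X=V\cup P$ is oriented. Theorem \ref{conf} and Lemma \ref{glue} give
$$\frac n2\Bigl(9-\frac8a\Bigr)\le4n+1+3\dim H_2(V;\F)\ ,$$
which is the assertion.
\qed

\begin{re}
Since $p\le a^n$, for fixed $a$ the lower bound grows like $\log p$. No faster growth is possible. The continued fraction with least absolute remainders gives, for every lens space, a plumbing with at most $\log_2p$ vertices.
\end{re}

\begin{co}
If the lens space of Theorem \ref{main} embeds smoothly in a closed oriented 4-manifold $X$ with $b_1(X)=0$, then
$$\dim H_2(X;\F)\ge\frac{a-8}{3a}\,n-\frac53\ .$$
Hence no such $X$ contains all lens spaces.
\end{co}

\pf The lens space $L$ separates $X$, because $H_3(X;\Z)=0$. Apply Theorem \ref{main} to both sides, and use the Mayer--Vietoris sequence together with $\dim H_2(L;\F)\le1$.
\qed

\begin{thm}
Let $s_1=2$ and $s_{i+1}=s_1\cdots s_i+1$. The Seifert fibered homology spheres $Y_N=\Sigma(2,3,7,43,\dots,s_N)$ satisfy
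$$b(Y_N)\ge\frac{N-7}3\ .$$
\end{thm}

\pf Let $P$ be the star-shaped plumbing with central weight $1$ and $N$ leaves of weights $s_1,\dots,s_N$. Since $1-\sum1/s_i=1/(s_1\cdots s_N)$, it is positive definite and unimodular, and its boundary is $\pm Y_N$. Thus $\beta(P)=3N+3$. The leaves of weights $s_2,\dots,s_N$ are disjoint spheres of odd square, and $\sum_{i\ge2}1/s_i<\frac12$. For a connected filling $V$, Theorem \ref{conf} and Lemma \ref{glue} give
$$4(N-1)-\tfrac12<3N+3+3\dim H_2(V;\F)\ .$$
Hence $3\dim H_2(V;\F)\ge N-7$.
\qed

\bigskip
\centerline{\large\bf References}
\bigskip
\parindent0cm
\parskip4pt

[AGL] Aceto, P.; Golla, M.; Larson, K.: {\it Embedding 3-manifolds in spin 4-manifolds}, J. Topology 10, 301--323 (2017)

[AMP] Aceto, P.; McCoy, D.; Park, J.: {\it Definite fillings of lens spaces}, J. Diff. Geom. 131, 1--41 (2025)

[AHS] Atiyah, M. F.; Hitchin, N. J.; Singer, I. M.: {\it Self-duality in four-dimensional Riemannian geometry}, Proc. Roy. Soc. London A 362, 425--461 (1978)

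[B] Ballinger, W.: {\it Configurations of spheres in $\#^n\mathbb{CP}^2$}, arXiv:2209.12851 (2022)

[DLM] Daemi, A.; Liu, X.; Miller Eismeier, M.: {\it Instantons, indefinite 4-manifolds, and Dehn surgery}, arXiv:2608.27904 (2026)

[D1] Donaldson, S. K.: {\it Connections, cohomology and the intersection forms of 4-manifolds}, J. Diff. Geom. 24, 275--341 (1986)

[D2] Donaldson, S. K.: {\it Floer homology groups in Yang--Mills theory}, Cambridge University Press (2002)

[DK] Donaldson, S. K.; Kronheimer, P. B.: {\it The geometry of four-manifolds}, Oxford University Press (1990)

[E] Edmonds, A. L.: {\it Homology lens spaces in topological 4-manifolds}, Illinois J. Math. 49, 827--837 (2005)

[FS1] Fintushel, R.; Stern, R. J.: {\it Pseudofree orbifolds}, Ann. of Math. 122, 335--364 (1985)

[FS2] Fintushel, R.; Stern, R. J.: {\it 2-torsion instanton invariants}, J. Amer. Math. Soc. 6, 299--339 (1993)

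[F] Furuta, M.: {\it Homology cobordism group of homology 3-spheres}, Invent. Math. 100, 339--355 (1990)

[GK] Golla, M.; Kegel, M.: {\it Lens spaces that cannot be obtained by two integral surgeries}, arXiv:2610.16431 (2026)

[JPP] Jo, W.; Park, J.; Park, K.: {\it On lens spaces bounding smooth 4-manifolds with $b_2=1$}, arXiv:2410.22719 (2024)

[MMR] Morgan, J. W.; Mrowka, T.; Ruberman, D.: {\it The $L^2$-moduli space and a vanishing theorem for Donaldson polynomial invariants}, International Press (1994)

[OT] Okonek, Ch.; Teleman, A.: {\it Quaternionic monopoles}, Comm. Math. Phys. 180, 363--388 (1996)

[OR] Orlik, P.; Raymond, F.: {\it Actions of the torus on 4-manifolds I}, Trans. Amer. Math. Soc. 152, 531--559 (1970)

[PT] Pidstrigach, V. Ya.; Tyurin, A. N.: {\it Invariants of the smooth structure of an algebraic surface arising from the Dirac operator}, Russian Acad. Sci. Izv. Math. 40, 267--351 (1993)

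[S] Sasahira, H.: {\it An $SO(3)$-version of 2-torsion instanton invariants}, arXiv:math/0701469 (2007)

[SS] Sibner, L. M.; Sibner, R. J.: {\it Classification of singular Sobolev connections by their holonomy}, Comm. Math. Phys. 144, 337--350 (1992)

[T1] Taubes, C. H.: {\it Self-dual connections on 4-manifolds with indefinite intersection matrix}, J. Diff. Geom. 19, 517--560 (1984)

[T2] Taubes, C. H.: {\it The stable topology of self-dual moduli spaces}, J. Diff. Geom. 29, 163--230 (1989)

[W1] Wall, C. T. C.: {\it Diffeomorphisms of 4-manifolds}, J. London Math. Soc. 39, 131--140 (1964)

[W2] Wall, C. T. C.: {\it On simply-connected 4-manifolds}, J. London Math. Soc. 39, 141--149 (1964)

\end{document}
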